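\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\la}{\lessapprox}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Failure of Landau damping near the Maxwellian]{Failure of nonlinear Landau damping in smooth norms near the Maxwellian for the unconfined Vlasov--Poisson system in 1D and 2D}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Vlasov--Poisson system in $\R^d$, $d\in\{1,2\}$, near the homogeneous Maxwellian. For real-analytic, integrable, neutral perturbations, the linearized electric field tends to zero in every $C^k$ norm. We prove that this is false for the nonlinear system, however small the perturbation. For generic data, the $C^{d+1}$ norm of the field is not bounded by any power of $t$. Polynomial localization does not restore stability: for every spatial weight there are arbitrarily small analytic data whose field becomes arbitrarily large in a fixed $C^k$ norm. Thus damping in all $C^k$ norms, as proved by Mouhot and Villani on the torus, fails in the unconfined setting in these dimensions. Whether the field itself decays in $L^\infty$ is not decided here.

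The instability is caused by long Langmuir waves, which are almost undamped and act resonantly on fast particles. The proof combines approximate solutions of arbitrary order, hyperbolic estimates for the exact characteristics, and a lower bound for the density at a caustic.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The stability problem}
Let $d\in\{1,2\}$. We consider solutions $F=\mu+f$ of the Vlasov--Poisson system on $\R^d_x\times\R^d_v$,
\begin{equation}\label{VP}
\begin{split}
&\partial_tf+v\cdot\nabla_xf+E\cdot\nabla_v(\mu+f)=0,\\
&E=\nabla_x\Delta_x^{-1}\rho,\qquad \rho=\int_{\R^d}f\,dv,
\end{split}
\end{equation}
near the Maxwellian $\mu(v)=(2\pi)^{-d/2}e^{-|v|^2/2}$.

On the torus, the field of a small analytic perturbation decays together with all its derivatives \cite{MV}. In the whole space, nonlinear damping has been proved near the Poisson equilibrium $c_d\jb{v}^{-d-1}$, in dimension three \cite{IPWW1} and in dimension two \cite{IN}. The basic question raised by these results is whether the same holds in the whole space for the Maxwellian, the equilibrium studied by Landau \cite{Landau}.

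The two equilibria differ at low frequencies. Both carry plasma oscillations, or Langmuir waves. A wave of wave number $\kappa\ll1$ lives for a time $\kappa^{-1}$ near the Poisson equilibrium, and longer than any power of $\kappa^{-1}$ near the Maxwellian. This does not prevent linear damping, see Lemma~\ref{linear}. We show that it prevents nonlinear damping in smooth norms in dimensions one and two, even for analytic data.

\subsection{Previous work}
In the periodic setting, the theorem of Mouhot--Villani \cite{MV} was extended to larger Gevrey classes in \cite{BMM1,GNR,IPWW3}. The known obstructions there come from limited regularity. Lin--Zeng \cite{LZ} constructed undamped waves which are small in low Sobolev norms. Bedrossian \cite{Bed} constructed chains of echoes from data small in high Sobolev norms. Luo \cite{Luo} obtained unbounded Sobolev norms at the Gevrey-$3$ threshold, with a radius that shrinks with the amplitude. The radius of analyticity of our data is fixed and arbitrary.

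For screened interactions in the whole space there are no long-lived waves. Damping then holds in finite regularity when $d\geq2$ \cite{BMM2,HNR1,HNX}, including decay of higher derivatives when $d\geq3$ \cite{TrN}. The data in \cite{HNR1} are localized only through integrability, as in Theorem~\ref{thm1} below. For the screened problem on the line near vacuum see \cite{Wei}.

For the Coulomb interaction, the linearized problem was studied in \cite{GS,BMM3,HNR2,IPWW2,ToN,LNX}. The nonlinear stability of the Poisson equilibrium was proved in $\R^3$ by Ionescu--Pausader--Wang--Widmayer \cite{IPWW1}, see also \cite{NWZ}. In $\R^2$ it was proved by Ionescu--Nguyen \cite{IN}, who obtained decay of $E$ in $C^2$ and a Lipschitz scattering profile. Their paper is the starting point of this one.

Our two physical mechanisms are classical. One is the trapping of particles by a wave, studied by O'Neil \cite{ON}. The other is the bunching of a beam after a velocity modulation \cite{Web}. What is new is that arbitrarily small localized analytic data produce them, and that they destroy the smoothness of the self-consistent field. The use of high-order approximate solutions in instability problems goes back to Grenier \cite{Gre}. We pass from norm inflation to unbounded orbits by a category argument, as in Hani \cite{Hani}.

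\subsection{Main results}
Fix any $\lambda>0$ and $q\geq10$, and write $\jb{z}=(1+|z|^2)^{1/2}$. For $w\geq0$ let $X_w$ be the Banach space of real functions $f_0$ which extend holomorphically to the complex $\lambda$-neighborhood of $\R^d\times\R^d$, with finite norm
\begin{equation}\label{norm}
\|f_0\|_w:=\int_{\R^d}\jb{x}^w\Big\{\sup_{v\in\R^d}\ \sup_{\substack{x',v'\in\mathbb C^d\\ |x'|,|v'|<\lambda}}\jb{v}^q|f_0(x+x',v+v')|+|E_0(x)|\Big\}\,dx.
\end{equation}
Here $E_0$ is the field of $f_0$. Its integrability implies the neutrality condition $\iint f_0\,dxdv=0$. We write $\|\cdot\|_{C^k}$ for the norm of $W^{k,\infty}$.

A \emph{solution} on $[0,T]$ consists of a gradient field $E\in C([0,T];L^2)\cap L^\infty([0,T];C^{1,\gamma})$, for some $\gamma>0$, and a function $F=\mu+f$ which is constant along the characteristics $\dot X=V$, $\dot V=E(t,X)$ and satisfies $\operatorname{div}E=\rho$.

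\begin{theorem}[Generic failure of damping]\label{thm1}
The complete metric space $\mathcal P=\{f_0\in X_0:\mu+f_0\geq0\}$ contains a dense $G_\delta$ set $\mathcal G$ with the following property. Every global solution of \eqref{VP} with datum in $\mathcal G$ satisfies, for all $A>0$ and $\gamma\in(0,1)$,
\begin{align}
&\sup_{t\geq0}\ \jb{t}^{-A}\|E(t)\|_{C^{d+1}}=\infty,\label{gen1}\\
&\sup_{t\geq0}\ \jb{t}^{-A}\big(\|f(t)\|_{C^\gamma_{x,v}}+\|E(t)\|_{L^\infty}\big)=\infty.\label{gen2}
\end{align}
In particular this happens for arbitrarily small data.
\end{theorem}

By \eqref{gen2}, for these data one cannot have both a bounded field and convergence of the profile $f(t,x+tv,v)$ in a H\"older norm.

\begin{theorem}[Norm inflation for localized data]\label{thm2}
Let $w\geq0$.

(i) Assume that $w<(3-d)/2$, $A\geq1$, and $\gamma\in(0,1)$. For all large $T$ there is a datum $f_0^T$ with $\mu+f_0^T>0$ and $\lim_{T\to\infty}\|f_0^T\|_w=0$, such that every solution on $[0,T]$ with this datum satisfies
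\[
\sup_{t\leq T}\|E(t)\|_{C^{d+1}}>T^A,\qquad \sup_{t\leq T}\big(\|f(t)\|_{C^\gamma_{x,v}}+\|E(t)\|_{L^\infty}\big)>T^A.
\]

(ii) For arbitrary $w$ there are an integer $k_0$ and data $f_0^T$ with $\mu+f_0^T>0$ and $\lim_{T\to\infty}\|f_0^T\|_w=0$, such that for all large $T$ every solution on $[0,T]$ with this datum satisfies
\[
\sup_{t\leq T}\|E(t)\|_{C^{k_0}}>T.
\]
\end{theorem}

\begin{remark}
The statements apply to every solution, so the proofs use no existence theory. By the classical arguments, as in \cite{UO}, a smooth solution exists and continues as long as its field stays bounded. Hence the inflation in Theorem~\ref{thm2} does take place within the lifespan.
\end{remark}

\begin{remark}
These theorems do not settle every form of the damping question. We do not decide whether $\|E(t)\|_{L^\infty}\to0$. In Theorem~\ref{thm2}(ii) the index $k_0$ depends on the weights, so a fixed number of derivatives may still decay for sufficiently localized data. As in \cite{IPWW1,IN}, the data are small with polynomial weights in $v$; they are not bounded by a small multiple of $\mu$. The constructions give no small data in dimension three.
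\end{remark}

\subsection{Main ideas of the proof}
Our data consist of Langmuir waves of wave number $\kappa=T^{-\delta}$ and a very dilute beam. The beam moves at the phase velocity $\approx\kappa^{-1}$, where the Maxwellian is negligible.

\subsubsection{Trapping}
In the frame of the beam, a wave of amplitude $a$ exerts a pendulum force. Its effect is large over a time $T$ once $\kappa aT^2\gg1$. The wave must cover the path of the beam, of length about $T$. Its width must be about $T^{1/2}$, so that it does not diffract. Its $L^1$ norm is therefore about
\[
T^{-2}\cdot T\cdot T^{(d-1)/2}=T^{-(3-d)/2},
\]
which is small exactly when $d\leq2$. We place the beam at the hyperbolic point of the pendulum for $N=(\log T)^2$ e-folding times. The beam is compressed into a sheet of thickness about $e^{-N}$. Reversing the sign of the force then folds the sheet.

\subsubsection{Exact characteristics}
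The thickness of the sheet is far below the accuracy of our approximate solutions. We therefore argue by contradiction. A polynomial bound in $C^{d+1}$, interpolated with an $L^2$ approximation of high order, shows that the exact force is $C^1$-close to the pendulum force. Hyperbolicity is stable under such perturbations, so the exact flow also produces a sheet and a fold.

\subsubsection{The caustic}
At the fold, the density of the sheet rises from zero to about $\eps^{d-1/2}$ over a distance $\eps$. This is incompatible with $\rho\in C^d$, unless other particles cancel the singularity. We exclude this by testing against a function that travels with the fold. The contribution of particles with a different normal velocity is small, by the transport equation alone.

\subsubsection{Bunching}
A strongly localized wave decays like $t^{-d/2}$. Crossing it at time $T$ still changes the velocity of a resonant particle by a multiple of $T^{(1-d)/2}$. When $d\leq 2$ this exceeds the local velocity spread $T^{-1}$ of the beam. The beam then focuses below the unit scale, which gives Theorem~\ref{thm2}(ii).

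\subsection{Organization}
Section 2 defines the data and states two main propositions. Section 3 contains general estimates. In Section 4 we describe the field and the characteristics in the trapping regime. The two propositions are proved in Sections 5 and 6, and the theorems in Section 7.

\section{Langmuir waves and the main propositions}

Throughout, $T$ is a large parameter and
\[
\kappa=T^{-\delta},\qquad m=T^{-B},\qquad N=(\log T)^2.
\]
The exponents $\delta\in(0,1/100]$ and $B$, and an integer $J$, will be fixed before $T$. Implicit constants, and exponents denoted by $C$, may depend on all fixed parameters but not on $T$. We write $Y\la Z$ if $Y\lesssim_\nu T^\nu Z$ for every $\nu>0$. We fix an even cutoff $\chi\in C_c^\infty(-2,2)$ with $0\leq\chi\leq1$ and $\chi=1$ on $[-1,1]$. We normalize the Fourier transform by $u(x)=\int e^{ik\cdot x}\widehat u(k)\,dk$, and set $\Pi=\nabla\Delta^{-1}\operatorname{div}$.

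\subsection{The bulk and the beam}
For $x_0,v_0\in\R^d$ with $|v_0|\approx\kappa^{-1}$, let
\[
h_0(x,v)=m\,e^{-|x-x_0|^2-|v-v_0|^2}.
\]
Given a solution, let $h\geq0$ be the transport of $h_0$ by its characteristics, and write
\[
F=F_b+h,\qquad F_b=\mu+\sqrt\mu\,g,\qquad u=(E,g).
\]
The bulk $F_b$ is also constant along characteristics. The continuity equation gives $\partial_tE=-\Pi\int vf\,dv$. With $D=\nabla_v-v/2$ we obtain
\begin{equation}\label{ueq}
\begin{split}
(\partial_t-\cL)u&=-\Big(\Pi\int vh\,dv,\ E\cdot Dg\Big),\\
\cL u&:=\Big(-\Pi\int v\sqrt\mu\,g\,dv,\ E\cdot v\sqrt\mu-v\cdot\nabla_xg\Big).
\end{split}
\end{equation}
On pairs whose first component is a gradient, $\cL$ is skew-adjoint for the norm $\|u\|^2=\|E\|_{L^2_x}^2+\|g\|_{L^2_{x,v}}^2$. The same is true of its restriction $\cL_k$ to each frequency $k\neq0$.

\subsection{Langmuir waves and initial data}
For small $k$, let $\omega(k)=1+\frac32|k|^2+O(|k|^4)$ be the analytic root of the truncated Bohm--Gross relation \cite{BG}
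\[
\omega^2=\sum_{j=0}^J(2j+1)!!\,|k|^{2j}\omega^{-2j},
\]
and let $\omega_0=\omega(\kappa e_1)$. For a profile $p$ supported in $\{\kappa/2\leq|k|\leq2\kappa\}$ define
\begin{equation}\label{u1}
\begin{split}
u_1=(E_1,g_1)&:=\Re\int e^{i(k\cdot x-\omega(k)t)}\Big(\frac k{|k|},\ i\Gamma_k(v)\Big)p(k)\,dk,\\
\Gamma_k(v)&:=\frac{k\cdot v}{|k|\omega}\sqrt{\mu(v)}\ \sum_{j=0}^{2J}\Big(\frac{k\cdot v}\omega\Big)^j.
\end{split}
\end{equation}
By the values of the Gaussian moments, each mode solves the first component of $(\partial_t-\cL)u=0$ exactly. The error in the second component is $-(k\cdot v/|k|)(k\cdot v/\omega)^{2J+1}\sqrt\mu$. Moreover $\int\sqrt\mu\,\Gamma_k\,dv=|k|(1+O(|k|^{2J}))$, so the Poisson equation holds to high order.

Our initial data are the entire functions
\begin{equation}\label{data}
f_0=\sqrt\mu\,g_1(0)\,e^{-(\kappa|v|)^{2J}}+h_0-\mu\int h_0\,dv.
\end{equation}
The last two terms together carry no charge. Thus
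\begin{gather}
\|u(0)-u_1(0)\|+\sup_t\|(\partial_t-\cL)u_1\|\lesssim\kappa^{2J-1}\|p\|_{L^2}+m,\label{quasi}\\
f_0\geq-C\big(\kappa^{-1}\|p\|_{L^1}+m\big)\mu.\label{pos}
\end{gather}
We will always have $\kappa^{-1}\|p\|_{L^1}+\|p\|_{L^2}\to0$ as $T\to\infty$.

\subsection{The main propositions}

\begin{proposition}[Trapping]\label{propA}
Let $0\leq w<(3-d)/2$, $A\geq1$, and $\gamma\in(0,1)$. One can choose $\delta,B,J$, and then $p,x_0,v_0$ for each large $T$, so that $\|f_0\|_w\to0$ and no solution on $[0,T]$ with datum \eqref{data} satisfies either of the bounds
\begin{align}
&\sup_{t\leq T}\|E(t)\|_{C^{d+1}}\leq T^A,\label{Ha}\\
&\sup_{t\leq T}\big(\|f(t)\|_{C^\gamma_{x,v}}+\|E(t)\|_{L^\infty}\big)\leq T^A.\label{Hb}
\end{align}
\end{proposition}

\begin{proposition}[Bunching]\label{propB}
Let $w\geq0$. One can choose $\delta,B,J,k_0$, and then $p,x_0,v_0$ for each large $T$, so that $\|f_0\|_w\to0$ and no solution on $[0,2T]$ with datum \eqref{data} satisfies
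\begin{equation}\label{Hc}
\sup_{t\leq2T}\|E(t)\|_{C^{k_0}}\leq2T.
\end{equation}
\end{proposition}

\section{Some preliminary estimates}

Let $(X_s,V_s)$ be the characteristic through $(x,v)$ at time $t$. The flow preserves Lebesgue measure, and
\begin{equation}\label{duh}
f(t,x,v)=f_0(X_0,V_0)-\int_0^tE(s,X_s)\cdot\nabla\mu(V_s)\,ds.
\end{equation}
The same formula holds for $F_b-\mu$. If the datum is \eqref{data} and $\int_0^t\|E\|_{L^\infty}ds\leq1$, then $|V_s-v|\leq1$, and so
\begin{equation}\label{tails}
0\leq F_b\lesssim e^{-|v|^2/3},\qquad 0\leq h\lesssim m\,e^{-|v-v_0|^2/2}.
\end{equation}

\subsection{Stability of approximate solutions}

\begin{lemma}\label{stab}
Consider a solution on $[0,T_1]$, $T_1\leq2T$, with datum \eqref{data}. Assume that $\int_0^{T_1}\|E\|_{L^\infty}dt\leq T^{-\nu}$ for a fixed $\nu>0$. Let $u^a=(E^a,g^a)$ be smooth, with $E^a$ a gradient, and assume that
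\[
\|E^a\|_{L^2}+\|\jb{v}^ng^a\|_{L^2}\lesssim_n1\ \text{ for all }n,\qquad\int_0^{T_1}\|Dg^a\|_{L^\infty_xL^2_v}\,dt\leq1.
\]
Then, on $[0,T_1]$,
\[
\|u-u^a\|\lesssim T^2m+\|u(0)-u^a(0)\|+\int_0^{T_1}\|\mathcal R\|\,dt,\qquad\mathcal R:=(\partial_t-\cL)u^a+(0,E^a\cdot Dg^a).
\]
\end{lemma}

\begin{proof}
Let $u'=(E',g')=u-u^a$ and $S=\sup_t\|u'\|$. Formula \eqref{duh} for $F_b-\mu$ gives, for every $n$,
\begin{equation}\label{wg}
\|\jb{v}^ng'\|_{L^2}\lesssim_n1+\int_0^{T_1}\|E\|_{L^2}\,dt\lesssim T(1+S).
\end{equation}
The current $\int vh\,dv$ is $O(m/\kappa)$ in $L^1\cap L^\infty$. The difference of the quadratic terms is $E\cdot Dg'+E'\cdot Dg^a$, and $\cL$ and $E\cdot\nabla_v$ are skew. Hence
\[
\frac d{dt}\|u'\|^2\lesssim\Big(\frac m\kappa+\|\mathcal R\|\Big)\|u'\|+\|Dg^a\|_{L^\infty_xL^2_v}\|u'\|^2+\|E\|_{L^\infty}\iint|v||g'|^2.
\]
Split the last integral at $|v|=T^\nu$. By \eqref{wg} with $n$ large, it is at most $T^\nu\|u'\|^2+m^2(1+S)^2$. Gronwall's inequality concludes the proof.
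\end{proof}

\subsection{The linearized problem}
The next lemma is recorded only for comparison with the main theorems.

\begin{lemma}\label{linear}
For $f_0\in X_0$ and every $n$, the field of the linearized system satisfies $\|E(t)\|_{C^n}\lesssim_n\|f_0\|_0$ and $\lim_{t\to\infty}\|E(t)\|_{C^n}=0$.
\end{lemma}

\begin{proof}
Let $j(t,x)=\Pi\int vf_0(x-tv,v)\,dv$, and write $f=f_0(x-tv,v)-\mu\,v\cdot j+\sqrt\mu\,g$. Then
\[
(\partial_t-\cL)(E,g)=\big(0,\ \sqrt\mu\,(\partial_t+v\cdot\nabla_x)(v\cdot j)\big).
\]
By analyticity, the source has norm $\lesssim\|f_0\|_0|k|e^{-\lambda|k|(1+t)/2}$ at frequency $k$. Since $e^{t\cL_k}$ is unitary, $|\widehat E(t,k)|\lesssim\|f_0\|_0e^{-\lambda|k|/2}$. For each $k\neq0$, $\widehat E(t,k)\to0$ by linear Landau damping for the Maxwellian, see \cite[Section 3]{MV}. The lemma follows by dominated convergence.
\end{proof}

\section{Estimates for the field and the characteristics}\label{sec4}

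In this section and the next, we work in the setting of Proposition~\ref{propA}. Let
\begin{gather*}
\delta=\frac1{100}\Big(\frac{3-d}2-w\Big),\qquad\Theta=\frac T{N+10},\qquad a=\frac1{\kappa\Theta^2},\qquad\ell=T^{\frac12+\delta},\\
x_0=0,\qquad v_0=\frac{\omega_0}\kappa(1,\dots,1).
\end{gather*}
Notice that
\begin{equation}\label{sizes}
a\kappa T^2\la1,\qquad aT\leq\kappa^2.
\end{equation}
When $d=1$, everything that refers to a second coordinate is to be omitted.

\subsection{The profile}
Fix a smooth $\mathfrak b:\R\to[-1,1]$ equal to $1$ on $(-\infty,0]$ and to $-1$ on $[1,\infty)$. Let $b(s)=1+(N-s)N^{-2}$. Choose $b_1,b_2\in C_c^\infty(-1,N+11)$, with derivatives bounded uniformly in $T$, such that
\[
b_1(s)=b(s)\mathfrak b(s-N),\qquad b_2(s)=b(s)\qquad\text{on }[0,N+10].
\]
Let $c_j=\nabla\omega(\kappa e_j)$. Let $\Lambda_j$ be a matrix whose first column is $\Theta(v_0-c_j)$, and whose second column is orthogonal to it and has length $\ell$. Define the envelopes $A_j$ and the profile by
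\begin{gather*}
A_j\big(\Lambda_j(s,y)\big)=b_j(s)\chi(y),\\
p(k)=-ia\sum_{j=1}^d\widehat{A_j}(k-\kappa e_j)\,\chi\big(T^{-\delta/4}|\Lambda_j^{\top}(k-\kappa e_j)|\big).
\end{gather*}
Then $\|p\|_{L^1}\la a$ and $\|p\|_{L^2}\la aT$.

The first term of \eqref{data} and its field are obtained from $p$ by multipliers that are smooth at the scale $\kappa$. They are therefore $\la a\sum_j\jb{\Lambda_j^{-1}x}^{-10}$. The same holds with the weight $\jb{v}^q$ on the complex neighborhood in \eqref{norm}. Hence
\begin{equation}\label{small}
\|f_0\|_w\la a\,\frac\Theta\kappa\,\ell^{d-1}\Big(\frac T\kappa\Big)^w+m\kappa^{-q}\la T^{w-\frac{3-d}2+4\delta}+m\kappa^{-q}.
\end{equation}
This tends to zero if $B\geq q$.

On the support of the $j$-th term of $p$ we have $T|k-\kappa e_j|^2\lesssim\kappa^{3/2}$. Expanding $\omega$ to first order and removing the frequency cutoff gives, for $0\leq t\leq T$,
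\begin{equation}\label{E1}
E_1=a\sum_je_jA_j(x-c_jt)\sin(\kappa x_j-\omega_0t)+O(a\kappa).
\end{equation}
The gradient of the error is $O(a\kappa^2)$.

\subsection{Approximate solutions of high order}

\begin{lemma}\label{approx}
There is $u^a$ on $[0,T]$ satisfying the assumptions of Lemma~\ref{stab}, with $u^a(0)=u_1(0)$ and
\[
\|\mathcal R\|\lesssim\kappa^J,\qquad\|E^a-E_1\|_{L^\infty}+\kappa^{-1}\|\nabla(E^a-E_1)\|_{L^\infty}\lesssim a\kappa.
\]
\end{lemma}

\begin{proof}
For a pair $(E,g)$ with spatial frequencies $|k|\lesssim\kappa$, write $(E,g)=\cO(\sigma)$ if
\[
\sup_{t\leq T}\Big\||\widehat E|+(\kappa T)^{-j}\|\jb{v}^n\nabla_v^j\widehat g\|_{L^2_v}\Big\|_{L^r_k}\la\sigma T^{r-1}
\]
for $r\in\{1,2\}$ and all $j,n\geq0$. We use the same notation for single components. The operators $v$, $\nabla_x$, $D$ multiply $\sigma$ by $1$, $\kappa$, $\kappa T$, respectively. By Young's inequality, multiplication by a field that is $\cO(\sigma')$ multiplies $\sigma$ by $\sigma'$. By \eqref{u1}, both $u_1$ and $Dg_1$ are $\cO(a)$.

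\textbf{Step 1: a linear estimate.} We claim that
\begin{equation}\label{lin}
(\partial_t-\cL)(E,g)=\cO(\sigma/T),\quad(E,g)(0)=0\qquad\Longrightarrow\qquad(E,g)=\cO(\sigma).
\end{equation}
The bound for $j=n=0$ follows from the unitarity of $e^{t\cL_k}$. If $S$ denotes the second component of the source, then
\[
\widehat g(t)=\int_0^te^{-i(t-s)k\cdot v}\big(\widehat E\cdot v\sqrt\mu+\widehat S\big)(s)\,ds.
\]
This gives the bound for all $j,n$ with the loss of one factor $T$. Interpolation between $j=n=0$ and very large indices reduces the loss to $T^\nu$, for any $\nu>0$.

\textbf{Step 2: iteration.} For $n\geq2$ define $u_n=(E_n,g_n)$ by
\[
(\partial_t-\cL)u_n=(0,S_n),\qquad u_n(0)=0,\qquad S_n=-\sum_{j=1}^{n-1}E_j\cdot Dg_{n-j}.
\]
We prove by induction that
\begin{equation}\label{ind}
u_n=\cO(a\kappa^n),\qquad S_n=\cO(a\kappa^{n-1}/T).
\end{equation}
The case $n=2$ follows from $S_2=\cO(a^2)$, \eqref{sizes}, and \eqref{lin}.

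Let $n\geq3$. By \eqref{sizes}, the terms of $S_n$ with $j\geq2$ are $\cO(a\kappa^n/T)$, and the term with $j=1$ is $\cO(a\kappa^{n-1}/T)$. For the latter we use the oscillation in time. Dividing by $-i\omega(k)$ in \eqref{u1}, write $E_1=\partial_tU$ with $U=\cO(a)$. Then
\begin{align*}
(\partial_t+v\cdot\nabla_x)(U\cdot Dg_{n-1})={}&E_1\cdot Dg_{n-1}+(v\cdot\nabla_xU)\cdot Dg_{n-1}-U\cdot\nabla_xg_{n-1}\\
&+U\cdot D(E_{n-1}\cdot v\sqrt\mu)+U\cdot DS_{n-1}.
\end{align*}
The second term on the right is $\cO(\kappa a\cdot\kappa T\cdot a\kappa^{n-1})$. The last three terms are $\cO(a^2\kappa^{n-1})$, and so is
\[
\int v\sqrt\mu\ U\cdot Dg_{n-1}\,dv=-U\int\sqrt\mu\,g_{n-1}\,dv.
\]
By \eqref{sizes}, all of these are $\cO(a\kappa^n/T)$. Thus \eqref{lin} applies to $u_n+(0,U\cdot Dg_{n-1})$ with $\sigma=a\kappa^n$. Since $U\cdot Dg_{n-1}=\cO(a\kappa^n)$, this proves \eqref{ind}.

Take $u^a=u_1+\dots+u_J$. Its residual consists of the error in \eqref{quasi} and the terms $E_i\cdot Dg_j$ with $i+j>J$, which are $\cO(a\kappa^J/T)$. Finally,
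\[
\int_0^T\|Dg^a\|_{L^\infty_xL^2_v}\,dt\la T(a+\kappa T\cdot a\kappa^2)\la\kappa^2.\qedhere
\]
\end{proof}

\subsection{The exact force}
From now on we fix a solution on $[0,T]$ which satisfies \eqref{Ha} or \eqref{Hb}. We use the variables
\[
s=t/\Theta\in[0,N+10],\qquad\theta=\kappa(x-tv_0),\qquad\zeta=\kappa\Theta(v-v_0).
\]
The characteristics then solve
\begin{equation}\label{ode}
\theta'=\zeta,\qquad\zeta'=\mathbf F(s,\theta),\qquad\mathbf F:=E/a.
\end{equation}

\begin{lemma}\label{force}
If $B$ and $J$ are large enough, then \eqref{tails} holds on $[0,T]$, $\|u\|\lesssim1$, $|\mathbf F|+|\nabla_\theta\mathbf F|\lesssim1$, and
\begin{equation}\label{pend}
\mathbf F_j(s,\theta)=b_j(s)\sin\theta_j+O(\kappa)\qquad\text{in }C^1(\{|\theta|\leq N^3\}).
\end{equation}
If \eqref{Ha} holds, then also
\begin{equation}\label{regF}
|\nabla_\theta^2\mathbf F|\lesssim T^C,\qquad|\mathbf F(s,\theta)-\mathbf F(s',\theta)|\lesssim T^C|s-s'|^{3/4}.
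\end{equation}
\end{lemma}

\begin{proof}
First, $\|E\|_{C^{1,\gamma/2}}\lesssim T^{A'}$ with $A'$ independent of $B$ and $J$. This is clear under \eqref{Ha}. Under \eqref{Hb}, velocities change by at most $T^{A+1}$, so $|f|\lesssim T^{q(A+1)}\jb{v}^{-q}$. Interpolation with the $C^\gamma$ bound controls $\rho$ in $C^{\gamma/2}$, and the Schauder estimate applies.

Let $T_1\leq T$ be maximal with $\int_0^{T_1}\|E\|_{L^\infty}dt\leq\kappa$. Lemmas~\ref{stab} and \ref{approx} give $\|u-u^a\|\lesssim T^2(m+\kappa^J)$ on $[0,T_1]$. For large $B$ and $J$, interpolation with the $C^{1,\gamma/2}$ bound yields
\[
\|E-E^a\|_{C^1}\leq T^{-3}.
\]
In particular $\|E\|_{L^\infty}\lesssim a$, so $T_1=T$ by \eqref{sizes}. For $|\theta|\leq N^3$ we have $\Lambda_j^{-1}(x-c_jt)=(s,0)+O(T^{-1/3})$. Thus \eqref{pend} follows from \eqref{E1}.

The first bound in \eqref{regF} is immediate. For the second, $\|\partial_tE\|_{L^2}\lesssim1$ by \eqref{ueq}. We then use $\|G\|_{L^\infty}\lesssim\|G\|_{L^2}^{3/4}\|G\|_{C^{d+1}}^{1/4}$ for differences of $E$ in time.
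\end{proof}

\subsection{The characteristics near the hyperbolic point}
Let
\[
r=10^{-2},\qquad\eps=e^{-0.99N}.
\]
Every positive power of $\eps$ is eventually smaller than every negative power of $T$. We call a characteristic \emph{central} if $|\theta(0)|\leq\kappa N$. Along all other characteristics,
\begin{equation}\label{noncentral}
h\lesssim e^{-N^2}e^{-|v-v_0|^2/2}.
\end{equation}

\begin{lemma}[No return]\label{noreturn}
Consider a central characteristic. Let $S\leq N$ if $j=1$, and $S\leq N+10$ if $j=2$. If $|\theta(S)|\leq N$ and $|\theta_j(S)|<r$, then $|\theta_j|<r$ on $[0,S]$.
\end{lemma}

\begin{proof}
Since $\mathbf F$ is bounded, $|\theta|\lesssim N^2$ on $[0,S]$, so \eqref{pend} applies. If the conclusion fails, there is $s_1<S$ with $\theta_j'(s_1)=0$ and $|\theta_j(s_1)|\geq r$. Then $|\theta_j'|\lesssim N$ on $[0,S]$. The energy $H=\frac12|\theta_j'|^2-b(1-\cos\theta_j)$ satisfies
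\[
H(0)\geq-\kappa^2N^2,\qquad H'=N^{-2}(1-\cos\theta_j)+O(\kappa N).
\]
Before time $s_1$, the characteristic spends a time $\gtrsim N^{-1}$ in $\{r/2\leq|\theta_j|\leq r\}$. Hence $H(s_1)\gtrsim N^{-3}$. But $\theta_j'(s_1)=0$ gives $H(s_1)\leq0$.
\end{proof}

\begin{lemma}[The sheet]\label{sheet}
For $|z|\leq\kappa N$ and $y\in[-r/2,r/2]^d$, there is a unique characteristic $(\theta,\zeta)=(P,Q)(s,z,y)$ with $P(0)=z$ and $P(N)=y$ which stays in $[-r,r]^d$ for $s\leq N$. It is $C^1$ in $(z,y)$. For $s\in[N,N+10]$,
\begin{equation}\label{der}
|\partial_z(P,Q)|\lesssim\eps,\qquad|\partial_y(P,Q)|\lesssim1,
\end{equation}
and $|\partial_y^2P|\lesssim T^C$ if \eqref{Ha} holds. The map $y\mapsto Q(0,z,y)$ is injective, with
\begin{equation}\label{jac}
|\det\partial_yQ(0,z,y)|\gtrsim e^{-1.01dN}\geq\eps^{d+0.05}.
\end{equation}
Finally, $Q_j(N,z,y)\to2\sin(y_j/2)$ uniformly as $T\to\infty$.
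\end{lemma}

\begin{proof}
On $[0,N]\times[-r,r]^d$ we have $\mathbf F(s,0)=O(\kappa)$ and $|\nabla_\theta\mathbf F-I|\leq10^{-3}$. Write the equation as
\[
\theta-\theta''=\theta-\mathbf F(s,\theta).
\]
By the maximum principle, the Dirichlet inverse of $1-\partial_s^2$ has norm at most $1$ on $L^\infty(0,N)$. With either of the weights $e^{\pm0.99s}$, its norm is at most $(1-0.99^2)^{-1}<51$. The contraction principle gives existence, uniqueness, and $C^1$ dependence. The differentiated equation gives, on $[0,N]$,
\[
|\partial_zP|\lesssim e^{-0.99s},\qquad|\partial_yP|\lesssim e^{-0.99(N-s)},\qquad|\partial_y^2P|\lesssim\|\nabla_\theta^2\mathbf F\|_{L^\infty}.
\]
The equation gives the same bounds for $Q=P'$, and Gronwall's inequality extends them to $[N,N+10]$.

For fixed $z$, the map $\zeta(0)\mapsto\theta(N)$ is a left inverse of $y\mapsto Q(0,z,y)$. Along these characteristics its derivative is $O(e^{1.01N})$. This proves \eqref{jac}.

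Lastly, $|P(s)|\lesssim\kappa N+e^{-0.99(N-s)}$ on $[0,N]$. So every limit of $P_j(N+\cdot)$ as $T\to\infty$ solves $\theta''=\sin\theta$ on $(-\infty,0]$ and vanishes at $-\infty$. Such a solution satisfies $\theta'=2\sin(\theta/2)$.
\end{proof}

For $y\in\R$, let $Z(\tau,y)$ solve
\[
Z_{\tau\tau}=\mathfrak b(\tau)\sin Z,\qquad Z(0,y)=y,\qquad Z_\tau(0,y)=2\sin(y/2).
\]
Define $Z^+$ in the same way, with $\mathfrak b$ replaced by $1$. For $|y|\leq r$, $Z^+(\tau,y)$ vanishes only if $y=0$. By Lemmas~\ref{force} and \ref{sheet}, uniformly for $\tau\in[0,10]$,
\begin{equation}\label{limit}
(P_1,Q_1,P_2)(N+\tau,z,y)\longrightarrow\big(Z(\tau,y_1),Z_\tau(\tau,y_1),Z^+(\tau,y_2)\big).
\end{equation}

\begin{lemma}[The fold]\label{fold}
There are $\tau_*\in(0,9)$ and $y_*\in(-r/4,r/4)$ such that $Z_y(\tau_*,y_*)=0$ and $Z_{yy}(\tau_*,y_*)<0$.
\end{lemma}

\begin{proof}
The function $Z(\tau,\cdot)$ is odd and real-analytic. It is not constant, because $Z(\tau,2\pi)=2\pi$. Fix a small $\bar y\in(0,r/4)$. For $\tau\geq1$, $Z(\cdot,\bar y)$ is a small oscillation of a pendulum, so it vanishes at some $\bar\tau\in[1,5]$. By oddness, $Z(\bar\tau,\cdot)$ vanishes at $\pm\bar y$ and is positive somewhere in between. Thus $Z(\tau,\cdot)$ has a local maximum in $(-\bar y,\bar y)$ for all $\tau$ near $\bar\tau$.

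Since $Z_y$ solves a linear second-order equation with $Z_y(0,y)=1$, we have $Z_{y\tau}\neq0$ wherever $Z_y=0$. So $\{Z_y=0\}$ is a smooth curve. By Sard's theorem we can choose $\tau_*$ near $\bar\tau$ which is a regular value of the coordinate $\tau$ on this curve. All critical points of $Z(\tau_*,\cdot)$ are then nondegenerate.
\end{proof}

\section{Proof of Proposition \ref{propA}}

The smallness of the data is \eqref{small}. We regard $F$ as a function of $(s,\theta,\zeta)$.

\subsection{The H\"older bound}
Assume \eqref{Hb}, and let $\zeta_0=Q(N,0,0)$. The characteristic through $(N,0,\zeta_0)$ starts at $x=0$ with $|v-v_0|\leq1$. Hence $F(N,0,\zeta_0)\geq m/e$.

By Lemmas~\ref{noreturn} and \ref{sheet}, every central characteristic with $\theta(N)=0$ has $|\zeta(N)-\zeta_0|\lesssim\eps$. So \eqref{tails} and \eqref{noncentral} give $F(N,0,\zeta_0+\eps^{1/2}e_1)\lesssim e^{-N^2}$. At both points $\mu\lesssim e^{-N^2}$. Therefore $\|f(N\Theta)\|_{C^\gamma}\gtrsim m\eps^{-\gamma/2}$, which contradicts \eqref{Hb}.

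\subsection{The bound on the field}
Assume now \eqref{Ha}.

\textbf{Step 1: a point on the caustic.} Let $s_*=N+\tau_*$ and
\[
\Psi(s,\theta)=\theta_1-Z_\tau(\tau_*,y_*)(s-s_*)-C_0(s-s_*)^2-\theta_2^2.
\]
Take $C_0$ large. By \eqref{limit} and Lemma~\ref{fold}, the limit of the function $(\tau,y)\mapsto\Psi(N+\tau,P(N+\tau,0,y))$ has a strict local maximum at $(\tau_*,(y_*,0))$. Fix a compact neighborhood $\mathcal N$ of this point on which it is the only maximum.

For large $T$, the function itself attains its maximum $\Psi^\sharp$ over $\mathcal N$ at an interior point $(s^\sharp-N,y^\sharp)$, which tends to $(\tau_*,(y_*,0))$. Let
\[
(\theta^\sharp,\zeta^\sharp)=(P,Q)(s^\sharp,0,y^\sharp),\qquad n=\frac{\nabla_\theta\Psi}{|\nabla_\theta\Psi|}(s^\sharp,\theta^\sharp).
\]
Then $n\to e_1$, and at the maximum
\begin{equation}\label{crit}
n\cdot\partial_yP=0,\qquad\partial_s\Psi+\zeta^\sharp\cdot\nabla_\theta\Psi=0.
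\end{equation}

With $\mathbf F^\sharp=\mathbf F(s^\sharp,\theta^\sharp)$, pass to the accelerated frame
\[
\sigma=s-s^\sharp,\qquad\xi=\theta-\theta^\sharp-\sigma\zeta^\sharp-\tfrac12\sigma^2\mathbf F^\sharp,\qquad\pi=\zeta-\zeta^\sharp-\sigma\mathbf F^\sharp.
\]
Let $L=\eps^{4/5}$. By \eqref{regF}, in the window $\mathcal W=\{|\sigma|+|\xi|\leq10L\}$ we have
\begin{equation}\label{loc}
\mathcal TF+\mathbf G\cdot\nabla_\pi F=0,\qquad\mathcal T:=\partial_\sigma+\pi\cdot\nabla_\xi,\qquad|\mathbf G(\sigma,\xi)|\lesssim T^C\eps^{3/5}.
\end{equation}

\textbf{Step 2: one side of the caustic is empty.} We claim that there is a fixed $c>0$ with the following property. If a central characteristic passes through $\mathcal W$ with $|n\cdot\pi|\leq2c$, then at that moment
\begin{equation}\label{side}
n\cdot\xi\leq\eps.
\end{equation}

At that moment $\theta_2=o(1)$. By Lemma~\ref{noreturn}, $|\theta_2|<r$ at all earlier times, so $|\zeta_2|\lesssim1$. The maximum principle for $\theta_2''=b\sin\theta_2+O(\kappa)$ then gives $\theta_2(N)=o(1)$.

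Since $n\to e_1$, the point $(\theta_1,\zeta_1)$ is within $3c$ of $(Z,Z_\tau)(\tau_*,y_*)$. Solving backward, we get $\theta_1(N)=y_*+O(c)$. For small $c$, Lemmas~\ref{noreturn} and \ref{sheet} show that the characteristic is $P(\cdot,z,y)$, with $(s-N,y)\in\mathcal N$. By \eqref{der},
\[
\Psi(s,\theta)\leq\Psi^\sharp+C\kappa N\eps.
\]
On the other hand, \eqref{crit} gives $\Psi-\Psi^\sharp=(1+o(1))\,n\cdot\xi+O(L^2)$ on $\mathcal W$. This proves \eqref{side}.

\textbf{Step 3: the test function.} Choose $\varrho_0\in C_c^\infty(-3,3)$ such that its tenth derivative $\varrho=\varrho_0^{(10)}$ satisfies $\varrho\geq0$ on $(-\infty,1]$ and $\varrho\geq1$ on $[-1/2,1/2]$. To construct it, integrate a nonnegative bump ten times from the left, and cut off to the right of $2$. Let
\[
\varphi(\sigma,\xi)=\widetilde\chi\,\varrho(n\cdot\xi/\eps),\qquad\widetilde\chi=\chi(\sigma/L)\,\chi(n^\perp\cdot\xi/L),\qquad\psi(\pi)=\chi(n\cdot\pi/c).
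\]
The support of $\varphi$ lies in $\mathcal W$ and has measure $\lesssim\mathcal V:=\eps L^d$. Define
\[
I_{\rm near}=\iiint\varphi\psi F\,d\pi d\xi d\sigma,\qquad I_{\rm far}=\iiint\varphi(1-\psi)F\,d\pi d\xi d\sigma.
\]
We have $\int F\,d\pi=(\kappa\Theta)^d(1+\rho)$ and $\|\rho\|_{C^d}\lesssim T^A$. Integrating by parts $d$ times in the direction $n$ gives
\begin{equation}\label{total}
|I_{\rm near}+I_{\rm far}|\lesssim T^C\eps^d\,\mathcal V.
\end{equation}

\textbf{Step 4: particles crossing the caustic.} For $|n\cdot\pi|\geq c$ let
\[
\Phi=\sum_{j=0}^9(-1)^j\Big(\frac\eps{n\cdot\pi}\Big)^{j+1}(\mathcal T^j\widetilde\chi)\,\varrho_0^{(9-j)}(n\cdot\xi/\eps).
\]
The sum for $\mathcal T\Phi$ telescopes. Since $(\eps/L)^{10}=\eps^2$, we obtain
\[
|\mathcal T\Phi-\varphi|\lesssim\eps^2\jb{\pi}^{10},\qquad|\Phi|+|\nabla_\pi\Phi|\lesssim\eps\jb{\pi}^{10}.
\]
By \eqref{tails}, $\int\jb{\pi}^{10}F\,d\pi\lesssim T^C$. Testing \eqref{loc} against $(1-\psi)\Phi$ therefore yields
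\begin{equation}\label{far}
|I_{\rm far}|\lesssim T^C\eps^{8/5}\,\mathcal V.
\end{equation}
No bound on the derivatives of $F$ is used here.

\textbf{Step 5: particles moving with the caustic.} On the support of $\psi$ we have $|v|\gtrsim\kappa^{-1}$. By \eqref{tails} and \eqref{noncentral}, the bulk and the noncentral part of the beam contribute $O(T^Ce^{-N^2}\mathcal V)$ to $I_{\rm near}$. By \eqref{side}, the integrand for the central part of the beam is nonnegative. It suffices to bound a portion of it from below.

By \eqref{crit}, the matrix $\partial_yP(s^\sharp,0,y^\sharp)$ has a unit null vector $e$. For a large fixed $C_1$, consider the characteristics $P(\cdot,z,y)$ with
\[
|z|\leq\kappa,\qquad|e\cdot(y-y^\sharp)|\leq T^{-C_1}\eps^{1/2},\qquad|e^\perp\cdot(y-y^\sharp)|\leq T^{-C_1}L.
\]
Taylor's formula, \eqref{crit}, and Lemma~\ref{sheet} show that at $\sigma=0$ they satisfy
\[
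|n\cdot\xi|\leq\eps/4,\qquad|\xi|\leq L/2,\qquad|\pi|\leq\eps^{1/2}.
\]
For $|\sigma|\leq L$, their position $\xi$ changes by $O(L\eps^{1/2})=o(\eps)$. So $\varphi\psi\geq1$ along them during this time.

These characteristics carry $h\geq me^{-2}$. By \eqref{jac}, they fill a set of $(\theta,\zeta)$-measure $\gtrsim T^{-C}\eps^{d+0.05}\eps^{1/2}L^{d-1}$. Consequently
\[
I_{\rm near}\gtrsim T^{-C}\eps^{d-0.45}\,\mathcal V.
\]
Since $d-0.45<\min\{d,8/5\}$, this contradicts \eqref{total} and \eqref{far} for large $T$. The proof of Proposition~\ref{propA} is complete.\qed

\section{Proof of Proposition \ref{propB}}

In this section we choose
\begin{gather*}
\beta=T^{-\frac1{10w+10}},\qquad M=\beta^{-\frac1{1000}},\qquad\kappa=M^{-\frac1{10}},\qquad\eta=M\kappa^{-2}T^{\frac{d-3}2},\\
p(k)=\eta\,\chi\Big(\frac{|k-\kappa e_1|}\beta\Big),\qquad v_0=\frac{\omega_0}\kappa e_1,\qquad x_0=T\big(\nabla\omega(\kappa e_1)-v_0\big),
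\end{gather*}
and $B=10+2w+2q$. The wave starts at the origin, and the beam meets its center at time $T$. Since $p$ is smooth at the scale $\beta$,
\[
\|f_0\|_w\lesssim\eta\beta^{-w}+m(T/\kappa)^w\kappa^{-q}\longrightarrow0.
\]
We take $J$ and then $k_0$ large, and assume \eqref{Hc}.

\subsection{The field}
We first show that
\begin{equation}\label{Eerr}
\int_0^{2T}\|E\|_{L^\infty}dt\leq\beta,\qquad\sup_{t\leq2T}\|E-E_1\|_{L^2}\lesssim\mathfrak e:=M^3\beta^{\frac d2+1}T^{\frac d2-2}.
\end{equation}
Let $\mathbf a=\int e^{i(k\cdot x-\omega(k)t)}p(k)\,dk$. Since $\nabla^2\omega$ is close to $3I$, the dispersive estimate gives
\[
\|\mathbf a(t)\|_{L^\infty}\lesssim a(t):=\eta\min\{\beta^d,t^{-d/2}\},\qquad\|\mathbf a(t)\|_{L^2}\lesssim\eta\beta^{d/2}.
\]
The same bounds hold for $u_1$. They hold with an extra factor $\beta/\kappa$ for the difference $u_1-\Re[(e_1,i\Gamma_{\kappa e_1})\mathbf a]$. As $\Gamma_k$ is real, the leading part of $E_1\cdot Dg_1$ is the pure second harmonic $\Re[\frac i2\mathbf a^2]\,D_1\Gamma_{\kappa e_1}$.

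If the term $ik\cdot v$ is omitted from $\cL_k$, the spectrum of the resulting operator is $\{0,\pm i\}$. A finite Neumann series therefore gives a pair $\mathbf r$ such that
\[
(-2i\omega_0-\cL_{2\kappa e_1})\mathbf r=\big(0,-\tfrac i2D_1\Gamma_{\kappa e_1}\big)+O(\beta).
\]
Its components are a multiple of $e_1$ and a polynomial times $\sqrt\mu$, with bounded coefficients.

Let $u^a=u_1+\Re(\mathbf r\mathbf a^2)$, with $\Pi$ applied to the first component. On $\mathbf a^2$, the operators $\partial_t+2i\omega_0$ and $\nabla_x-2i\kappa e_1$ gain a factor $\beta$. Hence
\[
\|\mathcal R(t)\|\lesssim\big(\beta\kappa^{-1}a(t)+\kappa^{J}\big)\eta\beta^{d/2},\qquad\int_0^{2T}a(t)\,dt\la\eta T^{1-\frac d2}\leq M^2T^{-1/2}.
\]
For large $J$, both $\int_0^{2T}\|\mathcal R\|dt$ and $\|u^a-u_1\|$ are $O(\mathfrak e)$.

As long as $\int_0^t\|E\|_{L^\infty}ds\leq\beta$, Lemma~\ref{stab} gives $\|u-u^a\|\lesssim\mathfrak e$. Splitting at frequency $M$ and using \eqref{Hc}, we get
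\[
\|E-E^a\|_{L^\infty}\lesssim M\mathfrak e+TM^{-k_0}\ll\beta/T.
\]
A continuity argument proves \eqref{Eerr}. In particular \eqref{tails} holds on $[0,2T]$.

\subsection{The velocity modulation}
Write $E_1=\Re\mathbf E$ as in \eqref{u1}. For $|x-t\nabla\omega(\kappa e_1)|\geq C\beta T$ we have $\mathbf E=O(T^{-10})$. For $t\approx T$, stationary phase gives
\begin{equation}\label{wkb}
\mathbf E(t,x)=\frac{c_d\,e^{i\phi(t,x)}p(k)}{t^{d/2}\sqrt{\det\nabla^2\omega(k)}}\,\frac k{|k|}+O\big(\eta\beta^{-2}T^{-1-d/2}\big).
\end{equation}
Here $c_d\neq0$, $k$ solves $\nabla\omega(k)=x/t$, and $\phi=k\cdot x-\omega(k)t$. Notice that $\nabla_x\phi=k$.

Consider a line $\bar X(t)=x+tv$ with $|x-x_0|\leq N$ and $|v-v_0|\leq N$. It meets the wave during a time interval of length $O(\beta T)$, on which
\[
\frac{d^2}{dt^2}\phi(t,\bar X)=\frac1t\Big(v-\frac{\bar X}t\Big)\cdot(\nabla^2\omega)^{-1}\Big(v-\frac{\bar X}t\Big)\approx\frac1{\kappa^2T}.
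\]
Let $y(t)$ satisfy $|y|+T|\dot y|\leq M^2$. Replacing $\bar X$ by $\bar X+y$ multiplies the main term in \eqref{wkb} by $e^{ik\cdot y}$, up to an error of the size shown there. On the crossing interval, this factor has total variation $O(\beta M^2)$. Van der Corput's lemma gives
\begin{equation}\label{kick1}
\Big|\int_0^t\mathbf E(s,\bar X+y)\,ds\Big|\lesssim\eta\kappa T^{\frac{1-d}2}=\frac M{\kappa T},\qquad t\leq2T.
\end{equation}

Assume in addition that $|v-v_0|\leq\beta^{3/2}$. The crossing then takes place in $[T-C\beta T,T+C\beta T]$, and before it the integral is $O(T^{-9})$. The phase has one stationary point, determined by $k\cdot v=\omega(k)$. There $t/T=1+O(\beta^{3/2})$ and $k=\kappa e_1+O(\beta^{3/2})$, so $p(k)=\eta$. Stationary phase in time yields, for $t\geq T+C\beta T$,
\begin{equation}\label{kick2}
\int_0^tE_1(s,\bar X+y)\,ds=-\mathcal K\sin\big(\kappa(y_1(T)-z)\big)\,e_1+O(\beta^{1/3}/T).
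\end{equation}
The amplitude $\mathcal K\approx M/(\kappa T)$ is independent of the line. The shift $z=O(\kappa^{-1})$ depends on the line but not on $y$. Define the focusing time $t_*$ by
\begin{equation}\label{focus}
t_*=T+\Theta,\qquad\kappa\mathcal K\Theta=1+\Theta/T.
\end{equation}
Thus, in this section, $\Theta\approx T/M\gg\beta T$.

\subsection{The choice of a ray}
We ignore the beam particles with $|x-x_0|>N$ or $|v-v_0|>N$ at time $0$. Their total mass is $O(e^{-N^2/2})$. Splitting $E-E_1$ at frequency $M$, we obtain from \eqref{Hc} and \eqref{Eerr}
\[
\sup_{|y|\leq M^2}|E-E_1|(t,x+y)\leq G(t,x)+T^{-10},\qquad\|G(t)\|_{L^2}\lesssim M^3\mathfrak e.
\]
Call the particle starting at $(x,v)$ \emph{good} if
\[
T\int_0^{2T}G(t,x+tv)\,dt\leq M^{-2},
\]
and \emph{bad} otherwise. The free transport of $h_0$ has density $\lesssim m\jb{t}^{-d}$. By the inequalities of Minkowski and Chebyshev, the mass of the bad particles is
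\[
\la m\big(M^5\mathfrak e\,T^{2-d/2}\big)^2=mM^{16}\beta^{d+2}.
\]
By \eqref{kick1} and continuity, a good particle deviates from its own free line by $O(M/\kappa)$ in position and by $O(M/(\kappa T))$ in velocity. The field $E-E_1$ changes its velocity by $O(M^{-2}/T)$.

Let $\bar X(t)=x_0+t\bar v$ with $|\bar v-v_0|\leq\beta^{3/2}$. Consider the bad particles which satisfy
\begin{equation}\label{nearray}
|v-\bar v|\leq M^2/T\qquad\text{or}\qquad|X(t_*)-\bar X(t_*)|\leq M^2.
\end{equation}
A given particle satisfies \eqref{nearray} for a fraction $\lesssim(M^2T^{-1}\beta^{-3/2})^d$ of the admissible $\bar v$. We can therefore fix $\bar v$ so that these bad particles have mass at most $mT^{-d}\beta^{1/2}$.

\subsection{The caustic}
Let $z$ be the shift in \eqref{kick2} for this ray. In this section, let $\eps=M^{-1/2}$ and $\xi=x-\bar X(t)-ze_1$. Let $K$ be the least integer with $\eps^{K/2}\leq T^{-2B}$. Fix $0\leq\varrho_0\in C_c^\infty(1,2)$, not identically zero, and define
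\[
\varphi(t,x)=\chi(t-t_*)\,\chi(\xi_2)\,\varrho_0^{(K)}(\xi_1/\eps).
\]

A good particle can meet the support of $\varphi$ only if $|v-\bar v|\lesssim M/(\kappa T)$. For such a particle we use the coordinate $Y=x+Tv-\bar X(T)-ze_1$ in place of $v$. By \eqref{kick2} and \eqref{focus}, its position at the times $|t-t_*|\leq2$ is
\begin{equation}\label{cusp}
\xi=\Big(1+\frac\Theta T\Big)\Big(Y_1-\frac{\sin(\kappa Y_1)}\kappa,\ Y_2\Big)+O(M^{-4/5}).
\end{equation}
The largest part of the error is $(\Theta/T)(x_0-x+ze_1)$.

The error in \eqref{cusp} is $o(\eps)$. On the relevant set $\kappa Y_1=o(1)$, so $\xi_1=(1+o(1))\kappa^2Y_1^3/6$. Also $dv=T^{-d}dY$. By the choice of $\bar v$, the bad particles affect the integral below by $O(mT^{-d}\beta^{1/2})$. Hence, with a fixed $c>0$,
\[
\iiint\varphi h\,dvdxdt=mT^{-d}\Big(\frac\eps{\kappa^2}\Big)^{1/3}\Big(c\int_1^2\varrho_0^{(K)}(s)s^{-2/3}\,ds+o(1)\Big).
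\]
The last integral is nonzero, as $K$ integrations by parts show. Thus
\begin{equation}\label{lower}
\Big|\iiint\varphi h\,dvdxdt\Big|\gtrsim T^{-B-3}.
\end{equation}
On the other hand, if $k_0>K$, then \eqref{Hc} gives
\begin{equation}\label{upper}
\Big|\iiint\varphi F\,dvdxdt\Big|=\Big|\iint\varphi\rho\,dxdt\Big|\lesssim T\eps^K\lesssim T^{-2B}.
\end{equation}
It remains to show that the bulk cannot account for the difference.

\subsection{The contribution of the bulk}
We need some regularity of the field in time.

\begin{lemma}\label{timereg}
Let $I=[t_*-2,t_*+2]$. If $k_0$ is large enough, there is a field $\widetilde E$ on $I\times\R^d$ such that
\[
\|\widetilde E\|_{C^K(I\times\R^d)}\lesssim\eps^{-1/2},\qquad\|E-\widetilde E\|_{L^\infty(I\times\R^d)}\lesssim T^{-2B}.
\]
\end{lemma}

\begin{proof}
The moments $R_\alpha=\int v^\alpha f\,dv$ satisfy $\partial_tE=-\Pi(R_{e_i})_{i\leq d}$ and
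\[
\partial_tR_\alpha=-\sum_i\partial_{x_i}R_{\alpha+e_i}+\sum_i\alpha_iE_i\Big(R_{\alpha-e_i}+\int v^{\alpha-e_i}\mu\,dv\Big).
\]
The choice of $K$ gives $m\kappa^{-K-1}\leq1$. By \eqref{tails} and the bound $\|u\|\lesssim1$, the field and the moments with $|\alpha|\leq K+1$ are bounded in $L^2\cap L^\infty$.

Let $\mathsf P$ be a smooth projection to frequencies $\lesssim\Omega=T^\nu$, and set $(E^0,R^0_\alpha)=(\mathsf PE,R_\alpha)$. Define $(E^{j+1},R^{j+1}_\alpha)$, for $|\alpha|\leq K-j$, as follows. Insert the $j$-th iterate in the right-hand sides above, and apply $\mathsf P$ to the equation for the field. Then integrate in time from the left endpoint of $I$, with initial values $(\mathsf PE,R_\alpha)$.

The projection $\Pi$ is bounded on $L^4$. Multiplication by a function $U$ with frequencies $\lesssim\Omega$ has norm $\lesssim\Omega^j\|U\|_{L^\infty}$ on $W^{-j,4}$. By Bernstein's inequality and induction on $j\leq K$,
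\begin{gather*}
\sum_{i\leq j}\Big(\|\partial_t^iE^j\|_{L^4}+\|\partial_t^iR_\alpha^j\|_{W^{-j,4}}\Big)\lesssim\Omega^{C_j},\\
\|E-E^j\|_{L^4\cap L^\infty}+\|R_\alpha-R^j_\alpha\|_{W^{-j,4}}\lesssim\Omega^{C_j}\sup_I\|E-\mathsf PE\|_{L^4\cap L^\infty},
\end{gather*}
where $C_j$ depends only on $j$. For the second bound, write $ER-E^jR^j=(E-E^j)R+E^j(R-R^j)$. By \eqref{Hc}, the supremum is $\lesssim(T\Omega^{-k_0})^{1/2}$. Take $\widetilde E=E^K$, and choose $\nu$ small and then $k_0$ large.
\end{proof}

Let $\psi(v)=\chi(4|v|/|v_0|)$ and $\widetilde{\mathcal T}=\partial_t+v\cdot\nabla_x+\widetilde E\cdot\nabla_v$. On the support of $\psi$, the quantity $\widetilde{\mathcal T}\xi_1=v_1-\bar v_1$ has size $\approx\kappa^{-1}$. Define
\[
a_0=\chi(t-t_*)\chi(\xi_2)\psi(v),\qquad a_{j+1}=-\widetilde{\mathcal T}\Big(\frac{a_j}{v_1-\bar v_1}\Big).
\]
Lemma~\ref{timereg} gives $|a_j|\lesssim\eps^{-j/2}$ for $j\leq K$, and the same bound for $\nabla_va_j$ if $j<K$. We integrate by parts $K$ times, using $\widetilde{\mathcal T}F=\operatorname{div}_v\big((\widetilde E-E)F\big)$. This gives
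\[
\iiint\varphi\psi F=\eps^K\iiint a_K\,\varrho_0(\xi_1/\eps)F+O(T^{-2B})=O(T^{-2B}).
\]
By \eqref{tails}, $\iiint\varphi(1-\psi)F=\iiint\varphi h+O(T^{-2B})$. Together with \eqref{upper}, this shows that $\iiint\varphi h=O(T^{-2B})$. This contradicts \eqref{lower} and proves Proposition~\ref{propB}.\qed

\section{Proofs of Theorems \ref{thm1} and \ref{thm2}}

Theorem~\ref{thm2} follows from Propositions~\ref{propA} and \ref{propB}, the latter applied with $T/2$ in place of $T$. Positivity follows from \eqref{pos}.

We turn to Theorem~\ref{thm1}. For an integer $A\geq2$, let $\mathcal S_A\subset\mathcal P$ be the set of data which admit a global solution such that
\begin{equation}\label{SA}
\begin{split}
\text{either}\quad&\|E(t)\|_{C^{d+1}}\leq A\jb{t}^A\ \text{ for all }t,\\
\text{or}\quad&\|f(t)\|_{C^{1/A}_{x,v}}+\|E(t)\|_{L^\infty}\leq A\jb{t}^A\ \text{ for all }t.
\end{split}
\end{equation}
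Data outside $\bigcup_A\mathcal S_A$ satisfy the conclusions of the theorem. By Baire's theorem, it suffices to prove that each $\mathcal S_A$ is closed and has empty interior.

\textbf{Step 1: compactness.} Let $f_0^n\in\mathcal S_A$ be bounded in $X_0$ and converge locally uniformly to $f_0\in\mathcal P$. We claim that $f_0\in\mathcal S_A$. We may assume that the same alternative in \eqref{SA} holds for all $n$.

Fix a bounded time interval. The fields $E^n$ are uniformly bounded on it, so \eqref{duh} gives
\[
|f^n|\lesssim\jb{v}^{-q},\qquad\|\jb{v}^3f^n(t)\|_{L^2}\lesssim1+\int_0^t\|E^n\|_{L^2}\,ds.
\]
Since $\partial_tE^n=-\Pi\int vf^n\,dv$, Gronwall's inequality bounds $E^n$ and $\partial_tE^n$ in $L^2$. As in the proof of Lemma~\ref{force}, either alternative bounds $E^n$ in $C^{1,1/(2A)}$.

Along a subsequence, the fields therefore converge locally uniformly in $(t,x)$. So do the flows, the functions $f^n$, and their densities. The limit is a global solution with datum $f_0$, and it satisfies \eqref{SA}. This proves the claim. In particular, $\mathcal S_A$ is closed.

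\textbf{Step 2: empty interior.} Suppose that $f_0$ is an interior point of $\mathcal S_A$. Let $f_0^T$ be the data of Proposition~\ref{propA} with $w=0$, $\gamma=1/A$, and $A+1$ in place of $A$. Fix a small $\nu>0$ and then a large $T$. By \eqref{pos}, $f_0^T\geq-\nu\mu$.

For every $n$, the datum $(1-\nu)f_0(x,v)+f_0^T(x-ne_1,v)$ belongs to $\mathcal P$ and is close to $f_0$. Hence it belongs to $\mathcal S_A$. Since $\mathcal S_A$ is invariant under translations,
\[
(1-\nu)f_0(x+ne_1,v)+f_0^T(x,v)\in\mathcal S_A.
\]
These data are bounded in $X_0$ and converge locally uniformly to $f_0^T$ as $n\to\infty$. By Step 1, $f_0^T\in\mathcal S_A$. Since $A\jb{T}^A\leq T^{A+1}$, this contradicts Proposition~\ref{propA}. The proof of Theorem~\ref{thm1} is complete.\qed

\end{document}
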